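\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Triple points for uniformly elliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Tsirelson, the harmonic measures of three disjoint domains have no common part. We show that this fails, in every dimension $d\geq3$, for uniformly elliptic operators in divergence form with measurable coefficients: any finite number of disjoint domains can have the same elliptic measure. Our construction yields submartingales of class $(\Sigma)$ with a prescribed increasing process. It shows that every Ahlfors regular probability measure of dimension greater than $d-2$ on the boundary of a bounded uniform domain is an elliptic measure. It also gives a uniformly elliptic symmetric diffusion whose filtration is not Brownian. Conversely, we prove that triple points do not occur when the ellipticity constant is close to $1$.
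\end{abstract}
\maketitle

\section{Introduction}

Let $a$ be a Borel field of symmetric matrices on $\R^d$, with $\Lambda^{-1}I\leq a\leq\Lambda I$ for some constant $\Lambda$. The \emph{uniformly elliptic} operator
\begin{equation}\label{L}
L=\operatorname{div}(a\nabla)
\end{equation}
generates a diffusion $(Z_t)$ which resembles Brownian motion in many ways: it satisfies Gaussian bounds and Harnack's inequality, and it has the same polar sets (see \cite{stroock,FOT}). Its exit law from a bounded domain $\Omega$, starting from $p\in\Omega$, is the \emph{elliptic measure} $\omega^p_\Omega$. The \emph{triple point problem} asks whether three disjoint domains can satisfy
\begin{equation}\label{triple}
\omega^{p_1}_{\Omega_1}\wedge\omega^{p_2}_{\Omega_2}\wedge\omega^{p_3}_{\Omega_3}\neq0,
\end{equation}
that is, whether a boundary can have three sides for the diffusion.

In the plane the answer is no, because three disjoint domains have at most two common accessible boundary points. For the Laplacian in dimension $d\geq3$, the problem goes back to Bishop \cite{bishop} and to Eremenko, Fuglede and Sodin \cite{EFS}. Tsirelson \cite{tsirelson} proved that (\ref{triple}) is then impossible, through a study of Brownian filtrations. Tolsa and Volberg \cite{TV} found an analytic proof, and Azzam and Mourgoglou \cite{AM} extended the theorem to coefficients of vanishing mean oscillation. All these proofs use some regularity of $a$. The first needs a diffusion driven by Brownian motion, and the others need real analytic blow-up limits. To our knowledge, the case of measurable coefficients has remained open.\bigskip

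We settle this case here, and the answer is the opposite one. For every $d\geq3$ and every $m$, there are an operator (\ref{L}) and $m$ disjoint domains such that
\begin{equation}\label{equal}
\omega^{p_1}_{\Omega_1}=\omega^{p_2}_{\Omega_2}=\dots=\omega^{p_m}_{\Omega_m}.
\end{equation}

The problem is related to the following class of processes, introduced by Yor \cite{yor} and studied systematically by Nikeghbali \cite{nik}. We only need continuous ones.

\begin{defn}
A continuous nonnegative process $X$ is of \emph{class $(\Sigma)$} if $X=N+A$, where $N$ is a local martingale, $A$ is continuous and increasing, $N_0=A_0=0$, and $\int_0^\infty X_t\,dA_t=0$.
\end{defn}

The principle of \cite{nik} is that such a process can be understood from its increasing process alone, through the local martingales
\begin{equation}\label{AY}
f(A_t)X_t-\int_0^{A_t}f(x)\,dx,
\end{equation}
with no knowledge of its dynamics away from zero. A Green function, extended by zero and evaluated along $Z$ started on the boundary, is of class $(\Sigma)$, and its increasing process encodes the elliptic measure. This translation is the starting point of \cite{tsirelson}. In these terms, our construction amounts to fixing the increasing process and choosing the dynamics away from the boundary so as to produce it.\bigskip

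\noindent In Section 2, we reduce this task to finding a function and a divergence free vector field which form an acute angle. We also construct $m$ well connected domains with a common boundary. Such ``lakes of Wada'' with controlled geometry occur in the work of Rickman \cite{rickman} and of Drasin and Pankka \cite{DP} on quasiregular maps. Ours are simpler, since their topology does not matter.

\noindent In Section 3, we exhaust a domain by smooth sets and prove the uniform estimates needed to carry a flux from one of their boundaries to the next.

\noindent In Section 4, we show that, on any well connected domain, every Ahlfors regular probability measure of dimension $s>d-2$ on the boundary is an elliptic measure. The idea of choosing the Green function first and the operator afterwards is that of David and Mayboroda \cite{DM}, who treated the four corner Cantor set. Perstneva \cite{perstneva} then treated some Koch snowflakes. Their constructions are planar and adapted to these particular sets, and they give scalar coefficients, which ours does not.

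\noindent Finally, in Section 5, we prove (\ref{equal}) and deduce that the filtration of $Z$ is not Brownian. We also show that the number of sides is bounded in terms of $d$ and $\Lambda$, and that it is at most $2$ when $\Lambda$ is close to $1$.

\section{A first reduction and some examples}

Domains are bounded, and $d\geq2$ unless otherwise stated. For a domain $\Omega$ we write $K=\partial\Omega$ and $\delta(x)=\operatorname{dist}(x,\Omega^c)$. Recall that for $\varphi\in C_c^\infty(\R^d)$ one has $\int\varphi\,d\omega_\Omega^p=h(p)$, where $h$ is the continuous weak solution of $Lh=0$ in $\Omega$ with $h-\varphi\in H^1_0(\Omega)$.

\begin{defn}\label{potential}
Let $p\in\Omega$ and let $\mu$ be a probability measure on $K$. A \emph{potential} for $(\Omega,p,\mu)$ consists of a ball $B$ centred at $p$ with $\ov B\subset\Omega$, a continuous function $u$ on $\R^d$, and a Borel vector field $J$, such that:
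\begin{enumerate}
\item $u\in H_0^1(\Omega)$, $u=1$ on $\ov B$, $0<u<1$ on $\Omega\setminus\ov B$, and $u=0$ off $\Omega$;
\item for some $C$, almost everywhere,
\begin{equation}\label{acute}
|J|\leq C|\nabla u|,\qquad -J\cdot\nabla u\geq C^{-1}|\nabla u|^2;
\end{equation}
\item if $\varsigma$ is the uniform probability on $\partial B$, then for all $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{flux}
\int J\cdot\nabla\varphi\,dx=\int\varphi\,d\mu-\int\varphi\,d\varsigma .
\end{equation}
\end{enumerate}
\end{defn}

\begin{lem}\label{reduction}
Given a potential for $(\Omega,p,\mu)$, there is a uniformly elliptic field $a$ on $\Omega$ such that $J=-a\nabla u$ and $\omega_\Omega^p=\mu$.
\end{lem}

\begin{proof}
Put $e=-\nabla u$. Where $e\neq0$ and (\ref{acute}) holds, let
$$a=\frac{J\otimes J}{J\cdot e}+I-\frac{e\otimes e}{|e|^2},$$
and let $a=I$ elsewhere. Then $a$ is symmetric and $ae=J$ almost everywhere. The matrix above is positive definite, because $ay\cdot y=0$ forces $y$ to be parallel to $e$ and orthogonal to $J$. It is a continuous function of $(e,J)/|e|$, which ranges over a compact set. Hence $a$ is uniformly elliptic.

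By (\ref{flux}),
\begin{equation}\label{Lu}
\int a\nabla u\cdot\nabla\varphi\,dx=\int\varphi\,d\varsigma-\int\varphi\,d\mu,\qquad\varphi\in C_c^\infty(\R^d).
\end{equation}
By density and the trace theorem, $\int a\nabla u\cdot\nabla\psi\,dx=\int\psi\,d\varsigma$ for all $\psi\in H_0^1(\Omega)$. Take $\psi=h-\varphi$, with $h$ as above, and add (\ref{Lu}). Since $u\in H_0^1(\Omega)$ and $Lh=0$, we get
$$0=\int a\nabla u\cdot\nabla h\,dx=\int h\,d\varsigma-\int\varphi\,d\mu .$$
Finally $a=I$ in $B$, so $\int h\,d\varsigma=h(p)$.
\end{proof}

\begin{rem}
Formula (\ref{Lu}) says that $Lu=\mu$ outside $\ov B$. In probabilistic terms, $u(Z)$, started on $K$ and stopped on $\ov B$, is of class $(\Sigma)$, and its increasing process is the additive functional with Revuz measure $\mu$. Thus potentials on different domains, for the same $\mu$, have the same increasing process. We return to this in Theorem \ref{filtration}.
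\end{rem}

We now describe the domains and the measures for which potentials will be constructed. A measure $\mu$ with support $K$ is \emph{$s$-regular} if $C^{-1}r^s\leq\mu(B(\xi,r))\leq Cr^s$ for all $\xi\in K$ and $0<r\leq1$.

\begin{defn}\label{well}
A domain $\Omega$ is \emph{well connected} if there are a constant $C_0$, a function $\beta$ and, for all small $r>0$, sets $E_r$ such that:
\begin{enumerate}
\item[(i)] $\{\delta\geq C_0r\}\subset E_r\subset\{\delta\geq r\}$;
\item[(ii)] every point of $\ov\Omega$ is within distance $C_0r$ of $E_r$;
\item[(iii)] for each $R\geq1$, two points of $E_r$ at distance at most $Rr$ are joined in $E_r$ by a path of diameter at most $\beta(R)r$.
\end{enumerate}
\end{defn}

\begin{ex}[Uniform domains]\label{uniform}
Suppose that any $x,y\in\Omega$ are joined by a curve of length at most $C|x-y|$, each point $z$ of which is within arclength $C\delta(z)$ of an endpoint. Put $r'=(1+C)r$, and let $E_r$ be the union of all such curves with both endpoints in $\{\delta\geq r'\}$. On these curves $\delta(z)\geq r'-C\delta(z)$, which gives (i). A point of $E_r$ with $\delta<r'$ is joined in $E_r$ to $\{\delta\geq r'\}$ by an arc of length at most $Cr'$, which gives (iii). For (ii), follow a curve towards a fixed point of $\Omega$ for a length $Cr'$. So $\Omega$ is well connected.
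\end{ex}

Our main example requires $d\geq3$.

\begin{prop}\label{lakes}
Let $d\geq3$ and $m\geq3$. There are disjoint well connected domains $\Omega_1,\dots,\Omega_m\subset(0,1)^d$ with a common boundary $K\supset\partial[0,1]^d$, which is the support of an $s$-regular probability measure with $s>d-2$.
\end{prop}

\begin{proof}
\emph{Construction.} Fix an integer $q\geq3m+8$ so large that
$$M:=q^d-m\,(d(q-1)+1)>q^{d-2}.$$
The cubes of generation $n$ are the closed cells of the grid $q^{-n}\Z^d$. The children of a cube are indexed by $k\in\{1,\dots,q\}^d$. Two cubes of the same generation are \emph{adjacent} if they share a $(d-1)$-dimensional face. A \emph{chain} is a sequence of successively adjacent cubes.

For $1\leq i\leq m$ put $c_i=3i+2$, and say that the values $c_i$ and $c_i+1$ are \emph{reserved} for $i$. The \emph{$i$-th cross} of a cube consists of the children having at least $d-1$ coordinates equal to $c_i$. Its \emph{hub} is $(c_i,\dots,c_i)$. It has $2d$ \emph{tips}, for which one coordinate $k_j$ equals $1$ or $q$. The \emph{substitute} of such a tip is obtained by changing $k_j$ to $2$ or $q-1$ respectively, and adding $1$ to $k_{j+1}$ (indices modulo $d$).

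Each cube will be blank or have a colour in $\{0,\dots,m\}$. In generation $0$, the cube $[0,1]^d$ is blank and the others have colour $0$. A coloured cube gives its colour to its children. In a blank cube $Q$ we give colour $i$ to the $i$-th cross, for $1\leq i\leq m$, with one exception. If a tip touches a neighbour of $Q$ which has a colour other than $i$, we colour its substitute instead. The other $M$ children of $Q$ stay blank.

Note that a newly coloured child has at least $d-1$ coordinates reserved for its colour. It lies in the interior of $Q$ unless it is a tip, and a tip meets $\partial Q$ only in the relative interior of one $(d-1)$-dimensional face. We claim two properties in every generation.

\smallskip
(A) \emph{Cubes of different colours are disjoint.}

We use induction. Since $2(d-1)>d$, two newly coloured children of $Q$ with different colours have a coordinate in which they take values reserved for different colours. These values differ by at least $2$, so the children are disjoint. Outside $Q$, the only coloured cubes that a coloured tip touches are the opposite tip of the same colour, or children of a neighbour of the same colour.

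\smallskip
(B) \emph{The cubes containing a given point $x$ can be labelled by some $\{0,1\}^l$, respecting adjacency, so that the coloured ones form a decreasing subset.}

This is clear in generation $0$. If no newly coloured cube contains $x$, the pattern at $x$ is the product of the previous pattern with a discrete cube, and the property persists. If a newly coloured child of $Q$ contains $x$, and $x$ is interior to $Q$, the coloured cubes at $x$ are one cube and some cubes adjacent to it. If $x\in\partial Q$, they are a tip together with either the opposite tip or all the cubes at $x$ on the other side of the face. Each of these patterns is decreasing for a suitable labelling.

\smallskip
Let $K_n$ be the union of the blank cubes of generation $n$, and $V_i^n$ the union of those of colour $i$. By (A), $\R^d\setminus K_n$ is the disjoint union of the interiors of $V_0^n,\dots,V_m^n$. Put
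$$K=\bigcap_nK_n,\qquad\Omega_i=\bigcup_n\operatorname{int}V_i^n .$$
The open sets $\Omega_0,\dots,\Omega_m$ partition $\R^d\setminus K$, and $\partial[0,1]^d=\partial\Omega_0\subset K$. Every blank cube meets $K$ and has a child of each colour $i\geq1$. Hence $\partial\Omega_i=K$ for $i\geq1$. Choosing blank children successively and uniformly at random defines a probability measure on $K$. It is $s$-regular with $s=\log M/\log q>d-2$.

\smallskip
\emph{Chains.} Fix $i\geq1$, and call a cube \emph{admissible} if it is blank or has colour $i$. By (A) and (B), the admissible cubes at a point form an increasing subset of $\{0,1\}^l$. So two admissible cubes which touch are joined by a chain of at most $2d+1$ admissible cubes.

Call a child \emph{free} if at least two of its coordinates are not reserved. Free children of admissible cubes are admissible, and every child touches a free child of the same cube. The free children of a cube include its corners, and they are connected by chains. Indeed, keeping two unreserved coordinates fixed, we can move all the others to $1$; since $d\geq3$, we can then move these two to $1$ in turn. Consequently, if two admissible cubes are joined by a chain of $k$ admissible cubes, any two of their admissible children are joined by a chain of at most $Ck$ admissible cubes.

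Two admissible cubes of generation $n$ at distance less than $q^{j-n}$ have ancestors of generation $(n-j)^+$ which are admissible and touch. They are therefore joined by a chain of at most $C^{j+1}$ admissible cubes. Now a cube of colour $i$ is joined, by a chain of colour $i$ within its parent, to the hub of the $i$-th cross. The hubs of two adjacent admissible cubes are joined by a straight chain of colour $i$. We conclude:

\smallskip
(C) \emph{Two cubes of generation $n$ and colour $i$ at distance at most $Rq^{-n}$ are joined by a chain of at most $C(R)$ cubes of colour $i$.}

\smallskip
\emph{The sets $E_r$.} Choose $n$ with $2r\leq q^{-n}<2qr$. Let $E_r$ be the set of centres of all translates of $[0,q^{-n}]^d$ contained in $V_i^n$. For $\Omega=\Omega_i$ we have $\delta\geq r$ on $E_r$. If $\delta(x)>2\sqrt d\,q^{-n}$, the translate centred at $x$ meets no blank cube, so $x\in E_r$. This is (i). Every point of $\ov\Omega_i$ lies in an admissible cube of generation $n-1$, which gives (ii). Each $x\in E_r$ is joined by a segment in $E_r$ to the centre of a cube of colour $i$ containing it, and so are the centres of two adjacent cubes of colour $i$. Thus (C) gives (iii). In particular $\Omega_i$ is connected.
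\end{proof}

\section{Some estimates for a smooth exhaustion}

In this section $\Omega$ is well connected and $\mu$ is an $s$-regular probability measure with support $K$. We work at a small scale $\ell$. Except in the statement of Theorem \ref{layer}, \emph{we take $\ell$ as the unit of length and $\ell^s$ as the unit of mass}. The constants $c,C$ and $C(R)$ never depend on $\ell$. Surface measure is denoted by $\sigma$.

\begin{lem}\label{exhaustion}
For small $\ell$ there is an open set $U=U_\ell$, with smooth boundary $S$, such that for a constant $C_1$:
\begin{enumerate}
\item[(a)] $\{\delta\geq C_1\}\subset U\subset\ov U\subset\{\delta\geq2d\}$, and every point of $\ov\Omega$ is at distance less than $C_1$ from $U$;
\item[(b)] near each closed cell of $\Z^d$, $U$ is an integer translate of one of finitely many smooth open sets, independent of $\ell$;
\item[(c)] two points of $\ov U$ at distance at most $R$ are joined in $\ov U$ by a path of diameter at most $C(R)$;
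\item[(d)] every point of $\ov\Omega\setminus U$ is joined to $K$ by a path of diameter at most $C_1$ which avoids $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E=E_{4d}$, and let $P_0$ be the set of vertices of the closed cells meeting $E$. A lattice point $z$ with $\delta(z)>d$ has a neighbour $z'$ with $\delta(z')^2\leq\delta(z)^2-1$: move towards a nearest point of $\Omega^c$, along the coordinate in which they differ most. Fix such a neighbour for each $z$. Iterating, we get a lattice path from any lattice point to $\{\delta\leq d\}$, its \emph{descent}. Let $P$ be the set of lattice points whose descent meets $P_0$. Then $\delta\geq3d$ on $P$.

Let $\psi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ near $0$, supported in $[-1,1]$, and such that $\psi(t)+\psi(1-t)=1$ on $[0,1]$. Put
$$\chi(x)=\sum_{z\in P}\prod_{j=1}^d\psi(x_j-z_j).$$
Near each cell, $\chi$ is a translate of one of $2^{2^d}$ functions. By Sard's theorem these have a common regular value $t_0\in(0,1)$. Let $U=\{\chi>t_0\}$, so that $\ov U=\{\chi\geq t_0\}$ and (b) holds. Since $\chi=1$ on the cells meeting $E$, and $\chi=0$ on the cells with no vertex in $P$, (a) follows from (i) and (ii).

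On a cell, $\chi$ is monotone in each variable when the others are fixed. So we can go from any point to a vertex without decreasing $\chi$, and also without increasing it. Thus a point of $\ov U$ is joined within its cell and within $\ov U$ to a point of $P$. Likewise, a point of $U^c$ is joined within $U^c$ to a lattice point outside $P$.

A point of $P\setminus P_0$ is not in $E$, so its descent has bounded length. The descent stays in $P$ until it reaches $P_0$, and $\chi=1$ along these edges. Hence every point of $\ov U$ is joined to $E$ in $\ov U$ by a path of bounded diameter, and (iii) gives (c).

The descent of a lattice point outside $P$ also has bounded length, and it stays outside $P$, so $\chi=0$ along it. From its end, a segment in $\{\delta\leq d\}$ leads to $\Omega^c$. A path from $\ov\Omega$ to $\Omega^c$ meets $K$, so (d) follows after enlarging $C_1$.
\end{proof}

By (b), there is a fixed $\rho\in(0,1)$ such that the geodesic balls of $S$ of radius at most $3\rho$ are uniformly bi-Lipschitz to Euclidean balls. Also $\sigma(S\cap B(y,R))\leq C(R)$ for all $y$. The surface $S$ need not be connected, but the next lemma shows that it is connected enough.

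\begin{lem}\label{extension}
For each $\varphi\in C^\infty(S)$ there is a bounded Borel function $\ov\varphi$ on $\ov\Omega\setminus U$ such that
\begin{equation}\label{ext1}
\int_S|\varphi-\ov\varphi|\,d\sigma\leq C\int_S|\nabla\varphi|\,d\sigma,
\end{equation}
and, whenever $y,y'\in\ov\Omega\setminus U$ are joined by a path of diameter at most $R$ avoiding $U$,
\begin{equation}\label{ext2}
|\ov\varphi(y)-\ov\varphi(y')|\leq C(R)\int_{S\cap B(y,C(R))}|\nabla\varphi|\,d\sigma .
\end{equation}
\end{lem}

\begin{proof}
Choose measurably a point $y^*\in S$ nearest to $y$. Let $\ov\varphi(y)$ be the mean of $\varphi$ on the geodesic ball of centre $y^*$ and radius $\rho$. Then (\ref{ext1}) follows from Poincar\'e's inequality on geodesic balls.

The segment $[y,y^*]$ avoids $U$ and has length at most $C_1$. So, using (c), we find an open ball $O=B(y,C(R))$ in which $y^*$ and $y'^*$ are joined both by a path in $U^c$ and by a path in $\ov U$. The sets $O\setminus U$ and $O\cap\ov U$ cover $O$ and meet along the smooth hypersurface $O\cap S$. Since $H_1(O)=0$, the Mayer--Vietoris sequence shows that
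$$H_0(O\cap S)\longrightarrow H_0(O\setminus U)\oplus H_0(O\cap\ov U)$$
is injective. Hence $y^*$ and $y'^*$ lie in the same component of $O\cap S$.

Join them by a shortest sequence of points of $O\cap S$ with successive geodesic distances at most $2\rho$. The geodesic balls of radius $\rho$ around every second point are disjoint, so the sequence has at most $C(R)$ terms. Poincar\'e's inequality on the balls of radius $3\rho$ now gives (\ref{ext2}).
\end{proof}

Next we move $\mu$ to $S$. For $\xi\in K$, let $S(\xi)$ be the set of points of $S$ joined to $\xi$ by a path in $B(\xi,C_1+2)\setminus U$. The relation $x\in S(\xi)$ is open in $S\times K$. The set $S(\xi)$ contains the geodesic ball of radius $\rho$ around $\xi^*$, so $c\leq\sigma(S(\xi))\leq C$. Define
$$\mu_\ell=\int_K\frac{\mathbf 1_{S(\xi)}\,\sigma}{\sigma(S(\xi))}\,\mu(d\xi).$$
By (d), each $x\in S$ belongs to $S(\xi)$ for all $\xi\in K$ in some ball of radius $1$ centred on $K$. The regularity of $\mu$ therefore gives
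\begin{equation}\label{density}
c\leq\frac{d\mu_\ell}{d\sigma}\leq C\quad\text{on }S.
\end{equation}
In the original units, $\mu_\ell$ is a probability measure, and it converges weakly to $\mu$ as $\ell\to0$.

Fix an integer $b\geq C_1$, and write $U',S',\mu'$ for the objects at scale $\ell/b$. By (a), $\ov U\subset U'$ and $\operatorname{dist}(S,S')\geq1$. Let $D=U'\setminus\ov U$, and let $v$ be the classical harmonic function in $D$ with $v=0$ on $S$ and $v=1$ on $S'$.

\begin{lem}\label{hopf}
We have $|\nabla v|+|\nabla^2v|\leq C$ on $\ov D$, and $|\nabla v|\geq c$ on $S\cup S'$. In particular $0<v<1$ in $D$.
\end{lem}

\begin{proof}
The upper bound follows from (b) and the Schauder estimates.

Every $x\in S$ is joined to $S'$ in $\ov D$ by a path of bounded diameter: stop the path in (d) when it meets $S'$. Every $x\in S'$ is likewise joined to $S$: by (a) and (c), join $x$ within $\ov{U'}$ to a nearby point of $U$, and stop on $S$.

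Let $Q$ be a cell and let $O$ be a concentric ball of large fixed radius. Let $v_O$ be the harmonic measure of $S'$ in $D\cap O$. Then $v\geq v_O$. By the previous paragraph, $v_O>0$ in each component of $D\cap O$ which borders $S\cap Q$. By Hopf's lemma, the normal derivative of $v_O$ has a positive minimum on $S\cap Q$. By (b), only finitely many configurations $(U\cap O,U'\cap O)$ occur, up to translation. Hence $|\nabla v|\geq c$ on $S$. The same argument applies to $1-v$ on $S'$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{layer}
Put $\alpha=s-d+2$. In the original units, there is a Borel vector field $J$ on $D$ such that, almost everywhere,
\begin{equation}\label{layer1}
|J|\leq C\ell^\alpha|\nabla v|,\qquad J\cdot\nabla v\geq c\,\ell^\alpha|\nabla v|^2,
\end{equation}
and
\begin{equation}\label{layer2}
\int_DJ\cdot\nabla\varphi\,dx=\int\varphi\,d\mu'-\int\varphi\,d\mu_\ell,\qquad\varphi\in C^\infty(\ov D).
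\end{equation}
\end{thm}

\begin{proof}
If $\widetilde J$ solves the problem in the units $\ell=1$, then $\ell^{s-d+1}\widetilde J(x/\ell)$ solves it in the original ones. So we keep $\ell=1$.

\smallskip
\emph{Step 1: the correct flux through $S'$.} The flow $\Phi_t$ of $\nabla v$ preserves volume. It enters $D$ through $S$ and leaves through $S'$, transversally. The critical points of $v$ form a null set, and $v$ increases strictly along all other orbits. By Poincar\'e's recurrence theorem, almost every point of $D$ therefore lies on an orbit $\gamma_x$ running from some $x\in S$ to $S'$. In the coordinates $y=\Phi_t(x)$ we have $dy=|\nabla v(x)|\,\sigma(dx)\,dt$, and similarly starting from $S'$. So the exit map from $S$ to $S'$ is a bijection up to null sets, and it preserves $|\nabla v|\sigma$.

Let $\theta$ be constant along orbits and equal to $|\nabla v|^{-1}\,d\mu'/d\sigma$ on $S'$. By (\ref{density}) and Lemma \ref{hopf}, $c\leq\theta\leq C$. Put $J^0=\theta\nabla v$, and let $\lambda$ be the measure $\theta|\nabla v|\sigma$ on $S$. Its density lies between two positive constants, and the exit map sends it to $\mu'$. For every bounded Borel vector field $H$,
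\begin{equation}\label{lines}
\int_DJ^0\cdot H\,dy=\int_S\lambda(dx)\int_{\gamma_x}H\cdot d\gamma .
\end{equation}
Thus $J^0$ has all the required properties, but with $\lambda$ in place of $\mu_\ell$.

\smallskip
\emph{Step 2: comparison of $\lambda$ and $\mu_\ell$.} We claim that
\begin{equation}\label{mismatch}
\Big|\int\varphi\,d(\lambda-\mu_\ell)\Big|\leq C\int_S|\nabla\varphi|\,d\sigma,\qquad\varphi\in C^\infty(S).
\end{equation}
Both measures have bounded densities, so by (\ref{ext1}) we may replace $\varphi$ by $\ov\varphi$ on the left. Put $\Gamma(y)=\int_{S\cap B(y,R_0)}|\nabla\varphi|\,d\sigma$, where $R_0$ is a large constant. By Fubini's theorem,
$$\int\Gamma\,dy+\int\Gamma\,d\mu\leq C\int_S|\nabla\varphi|\,d\sigma .$$
Every point of $S(\xi)$ or $S'(\xi)$ is joined to $\xi$ by a path of bounded diameter avoiding $U$. So (\ref{ext2}) gives
$$\Big|\int\ov\varphi\,d(\mu_\ell-\mu)\Big|+\Big|\int\ov\varphi\,d(\mu'-\mu)\Big|\leq C\int\Gamma\,d\mu .$$
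Each $\gamma_x$ has length at least $1$, so it can be cut into arcs of length between $1$ and $2$. By (\ref{ext2}), the increment of $\ov\varphi$ along such an arc is at most $C$ times the infimum of $\Gamma$ on it. Summing, and using (\ref{lines}) with $H=\Gamma\nabla v/|\nabla v|$, we get
$$\Big|\int\ov\varphi\,d(\lambda-\mu')\Big|\leq C\int_S\lambda(dx)\int_{\gamma_x}\Gamma\,|d\gamma|=C\int_D\Gamma\,|J^0|\,dy\leq C\int\Gamma\,dy .$$
This proves (\ref{mismatch}). By the Hahn--Banach theorem in $L^1$, there is a tangent vector field $W$ on $S$, with $|W|\leq C$, such that
\begin{equation}\label{W}
\int_SW\cdot\nabla\varphi\,d\sigma=\int\varphi\,d(\lambda-\mu_\ell),\qquad\varphi\in C^\infty(S).
\end{equation}

\smallskip
\emph{Step 3: correction along level sets.} Let $\Psi_t(x)$, $x\in S$, be the flow of $\nabla v/|\nabla v|^2$, so that $v(\Psi_t(x))=t$. By Lemma \ref{hopf}, there is a fixed $\eta\in(0,1)$ such that $(x,t)\mapsto\Psi_t(x)$ is a diffeomorphism of $S\times[0,\eta]$ onto a collar $T$ on which $|\nabla v|\geq c$. Its differential and the inverse of its differential are uniformly bounded. Denote its Jacobian by $\operatorname{Jac}$.

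Let $f_t$ be the density of $(1-t/\eta)\mu_\ell+(t/\eta)\lambda$ with respect to $\sigma$. Put $J=J^0$ on $D\setminus T$, and on $T$ put
$$J(\Psi_t(x))=\frac{f_t(x)\,\partial_t\Psi_t(x)+\eta^{-1}D\Psi_t(x)W(x)}{\operatorname{Jac}(x,t)} .$$
The second term is tangent to a level set of $v$. Hence $J\cdot\nabla v=f_t/\operatorname{Jac}\geq c$ and $|J|\leq C$ on $T$, and (\ref{layer1}) follows. For $\varphi\in C^\infty(\ov D)$ write $\varphi_t=\varphi\circ\Psi_t$. By (\ref{W}),
$$\int_TJ\cdot\nabla\varphi\,dy=\int_0^\eta\!\!\int_S(f_t\,\partial_t\varphi_t+\varphi_t\,\partial_tf_t)\,d\sigma\,dt=\int\varphi_\eta\,d\lambda-\int\varphi\,d\mu_\ell .$$
By (\ref{lines}), the integral over $D\setminus T$ equals $\int\varphi\,d\mu'-\int\varphi_\eta\,d\lambda$. Adding the two gives (\ref{layer2}).
\end{proof}

\section{Prescribing the exit distribution}

We now glue the layers together. The point is that Theorem \ref{layer} restores the prescribed flux on every surface, so the constants do not accumulate from one scale to the next.

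\begin{thm}\label{prescribe}
Let $\Omega\subset\R^d$ be well connected, let $p\in\Omega$, and let $\mu$ be an $s$-regular probability measure with support $\partial\Omega$, where $s>d-2$. Then $(\Omega,p,\mu)$ has a potential. Consequently $\omega_\Omega^p=\mu$ for some uniformly elliptic operator.
\end{thm}

\begin{proof}
Take $\ell_1<1$ so small that Section 3 applies and $p\in U_{\ell_1}$. For $n\geq1$, put $\ell_n=\ell_1b^{1-n}$, and let $U_n,\mu_n,D_n,v_n,J_n$ be the objects at scale $\ell_n$.

We need one more layer. Let $U_0=B$ be a ball centred at $p$ with $\ov B\subset U_1$, and put $\mu_0=\varsigma$. The set $D_0=U_1\setminus\ov B$ is connected by (c). Let $v_0$ be harmonic in $D_0$, equal to $0$ on $\partial B$ and to $1$ on $\partial U_1$. By Hopf's lemma, $\nabla v_0\neq0$ on $\partial D_0$. So Steps 1 and 3 of the last proof apply to $D_0$, with constants depending on this single layer. In Step 2, (\ref{mismatch}) is Poincar\'e's inequality on the sphere, since $\lambda-\varsigma$ has bounded density and total mass zero. This gives a field $J_0$ carrying $\mu_0$ to $\mu_1$.

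Put $t_0=1$ and $t_n=\ell_n^\alpha$ for $n\geq1$. Since $\alpha>0$, the sequence $(t_n)$ decreases to $0$, and $t_n-t_{n+1}=(1-b^{-\alpha})\ell_n^\alpha$ for $n\geq1$. Define
$$u=t_n-(t_n-t_{n+1})v_n\ \text{ on }\ov D_n,\qquad J=J_n\ \text{ on }D_n .$$
Let $u=1$ on $B$, $u=0$ off $\Omega$, and $J=0$ outside the layers. The sets $U_n$ exhaust $\Omega$, and $u\leq t_n$ off $U_n$. So $u$ is continuous on $\R^d$.

By (\ref{layer1}), the inequalities (\ref{acute}) hold on all the layers with a single constant. Taking $\varphi=v_n$ in (\ref{layer2}), we get
$$\int_{D_n}|\nabla u|^2\,dx\leq-C\int_{D_n}J\cdot\nabla u\,dx=C(t_n-t_{n+1}).$$
Hence the functions $(u-t_n)^+$, which are Lipschitz with compact support in $\Omega$, converge to $u$ in $H^1$. Thus $u\in H_0^1(\Omega)$ and $J\in L^2$. Summing (\ref{layer2}) gives
$$\int_{U_n}J\cdot\nabla\varphi\,dx=\int\varphi\,d\mu_n-\int\varphi\,d\varsigma,$$
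and (\ref{flux}) follows as $n\to\infty$. The last assertion is Lemma \ref{reduction}.
\end{proof}

\begin{cor}
Let $\Omega\subset\R^d$ be a bounded uniform domain whose boundary is Ahlfors regular of dimension $s>d-2$, and let $p\in\Omega$. For some uniformly elliptic operator, $\omega_\Omega^p$ is the normalized $s$-dimensional Hausdorff measure on $\partial\Omega$.
\end{cor}

\begin{proof}
Combine Theorem \ref{prescribe} with Example \ref{uniform}.
\end{proof}

\section{The triple point problem}

We first state the solution of the problem.

\begin{thm}\label{main}
Let $d\geq3$ and $m\geq3$. There are a $\Z^d$-periodic uniformly elliptic operator $L$, disjoint domains $\Omega_1,\dots,\Omega_m\subset(0,1)^d$ with a common boundary, and points $p_i\in\Omega_i$, such that
$$\omega^{p_1}_{\Omega_1}=\dots=\omega^{p_m}_{\Omega_m}.$$
\end{thm}

\begin{proof}
Take the domains and the measure $\mu$ of Proposition \ref{lakes}, and any points $p_i\in\Omega_i$. Theorem \ref{prescribe} gives a potential $(B_i,u_i,J_i)$ and a field $a_i$ on $\Omega_i$ for which $\omega_{\Omega_i}^{p_i}=\mu$. Let $a=a_i$ on $\Omega_i$ and $a=I$ on the rest of $[0,1)^d$, and extend $a$ periodically.
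\end{proof}

\begin{rem}
By (\ref{Lu}), $u_1-u_2$ solves $Lw=0$ outside $\ov B_1\cup\ov B_2$, and it vanishes on $\Omega_3$. So $L$ does not have the unique continuation property. That this can happen when $d\geq3$ is known from Miller's example \cite{miller}.
\end{rem}

We now turn to the diffusion $Z$ generated by this operator. We use the following standard facts \cite{stroock,FOT}. The process $Z$ is a Feller process with continuous paths, and its transition density is continuous with two-sided Gaussian bounds. If $w$ is bounded and continuous on $\R^d$ and $Lw=0$ in an open set, then $w(Z)$, stopped on leaving this set, is a martingale. We also need the following result.

\begin{thm}[Tsirelson \cite{tsirelson}; see also \cite{BEKSY}]\label{tsi}
In the filtration of a Brownian motion of finite or countable dimension, let $X^1,X^2,X^3$ be continuous nonnegative processes starting from $0$. Suppose that, for $i\neq j$, $X^iX^j=0$ and $X^i-X^j$ is a martingale. Then the three processes vanish identically.
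\end{thm}

Let $\ov u_i=\sum_{z\in\Z^d}u_i(\cdot-z)$. Let $\tau$ be the hitting time of $K+\Z^d$, and let $\zeta$ be the first time after $\tau$ at which $Z$ meets $\bigcup_i\ov B_i+\Z^d$. The time $\tau$ is finite because $K\supset\partial[0,1]^d$. The time $\zeta$ is finite by periodicity and the Gaussian lower bound. Put
$$X^i_t=\ov u_i(Z_{t\wedge\zeta})\,\mathbf 1_{\{t\geq\tau\}} .$$
Let $\iota$ be the unique index with $X^\iota_\zeta=1$, and let $g$ be the last zero of $\sum_iX^i$.

\begin{thm}\label{filtration}
Let $Z$ start from any point, and let $(\mathcal F_t)$ be any filtration, satisfying the usual conditions, with respect to which $Z$ is Markov with the semigroup generated by $L$.
\begin{enumerate}
\item The processes $X^1,\dots,X^m$ are of class $(\Sigma)$, with the same increasing process $A$.
\item The index $\iota$ is uniform on $\{1,\dots,m\}$ and independent of $k_g$ for every predictable process $k$. The variable $mA_\zeta$ is standard exponential.
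\item The filtration $(\mathcal F_t)$ is not that of a Brownian motion, of any finite or countable dimension. In particular, the natural filtration of $Z$ is not Brownian.
\end{enumerate}
\end{thm}

\begin{proof}
The processes $X^i$ are continuous and start from $0$, and $X^iX^j=0$ for $i\neq j$. By (\ref{Lu}), $\ov u_i-\ov u_j$ solves $Lw=0$ outside the periodized balls. By the strong Markov property at $\tau$, $X^i-X^j$ is a bounded martingale. Since $X^i=(X^i-X^j)^+$, Tanaka's formula shows that $X^i$ is of class $(\Sigma)$. The difference of two of the increasing processes is a continuous local martingale of finite variation, so it vanishes. This proves (1).

Let $k$ be bounded and predictable, and let $g^i_t$ be the last zero of $X^i$ before $t$. The balayage formula (\cite{RY}, Chapter VI, \S4) shows that
$$k_{g_t^i}X_t^i-\int_0^tk_r\,dA_r$$
is a local martingale. For $k=f(A)$ it is the martingale (\ref{AY}) of \cite[Theorem 2.1]{nik}. It is uniformly integrable, because $X^i\leq1$ and $\E[A_\zeta]\leq1$. On $\{\iota=i\}$ we have $g^i_\zeta=g$. Hence
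$$\E\big[k_g\mathbf 1_{\{\iota=i\}}\big]=\E\Big[\int_0^\zeta k_r\,dA_r\Big].$$
The right side does not depend on $i$, which gives the first part of (2). Take $k=e^{-\lambda A}$ with $\lambda>0$, and sum over $i$. Since $A_g=A_\zeta$, we get $\E[e^{-\lambda A_\zeta}]=m/(m+\lambda)$, which is the second part.

By (2), none of the $X^i$ vanishes identically. So (3) follows from Theorem \ref{tsi}.
\end{proof}\bigskip

To conclude, we show that the size and the roughness of the coefficients in Theorem \ref{main} are both necessary. The last step of the proof is a blow-up argument of the kind used in \cite{TV,AM}. We write $\operatorname{osc}(a;x,r)$ for the mean over $B(x,r)$ of the distance from $a$ to its mean on this ball.

\begin{thm}\label{converse}
Let $d\geq3$. There are $m_0$ and $\varepsilon_0>0$, depending only on $d$ and $\Lambda$, with the following property. Let $\Omega_1,\dots,\Omega_m$ be disjoint domains, $m\geq3$, such that $\nu=\bigwedge_i\omega_{\Omega_i}^{p_i}\neq0$. Then $m\leq m_0$, and
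$$\limsup_{r\to0}\operatorname{osc}(a;x,r)\geq\varepsilon_0\quad\text{for $\nu$-almost every }x.$$
\end{thm}

\begin{proof}
Write $\omega_i=\omega_{\Omega_i}^{p_i}$ and $B_r=B(x,r)$. By the differentiation theorem for measures, for $\nu$-almost every $x$ there are constants $\kappa_i>0$ such that, as $r\to0$,
\begin{equation}\label{point}
|\kappa_i\omega_i-\nu|(B_r)=o(\nu(B_r)),\qquad\liminf r^{-d}\nu(B_r)>0 .
\end{equation}
Fix such an $x$. Let $G_i$ be $\kappa_i$ times the Green function of $\Omega_i$ with pole $p_i$ \cite{GW}, extended by zero. Near $x$ it belongs to $H^1$ and satisfies $LG_i=\kappa_i\omega_i$. Let $M_i(r)^2$ be the mean of $G_i^2$ on $B_r$, and let $M=\max_iM_i$. The local boundedness of subsolutions and Caccioppoli's inequality \cite{GT} give, for small $r$ and $j=2,3$,
\begin{equation}\label{sub}
\sup_{B_{jr}}G_i+r^{1-d/2}\|\nabla G_i\|_{L^2(B_{jr})}+r^{2-d}\nu(B_{jr})\leq CM_i((j+1)r).
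\end{equation}
Here and below $C$ depends only on $d$ and $\Lambda$. In particular,
\begin{equation}\label{lower}
\liminf_{r\to0}r^{-2}M_i(r)>0\quad\text{for every }i.
\end{equation}

We claim that, for some $\eta=\eta(d,\Lambda)>0$, there are arbitrarily small $r$ with
\begin{equation}\label{scale}
\nu(B_{2r})\geq\eta\,r^{d-2}M(4r).
\end{equation}
Suppose not. Let $c_H$ be the Harnack constant, so that $\inf_{B_1}h\geq c_H\sup_{B_1}h$ for nonnegative solutions in $B_2$. Put $\Theta=\max(100,2/c_H)$, and call $r$ \emph{good} if $M(4r)\leq\Theta M(r)$. By (\ref{lower}) there are arbitrarily small good radii.

Take one, and rescale so that $r=1$ and $M(1)=M_i(1)=1$. Let $h$ be the solution in $B_2$ with the boundary values of $G_i$. Then $G_i\leq h\leq C\Theta$, so $h\geq c_H$ on $B_1$. Testing the equation of $G_i$ with $h-G_i$, and using Poincar\'e's inequality, we get
$$\|h-G_i\|^2_{L^2(B_2)}\leq C\Theta\,\kappa_i\omega_i(B_2)\leq C\Theta^2\eta .$$
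Given $\gamma>0$, it follows for small $\eta$ that $M_i(1/4)\geq c_H/2$ and $|B_1\setminus\Omega_i|\leq\gamma|B_1|$. So $r/4$ is good too, and the argument applies to every $r_k=4^{-k}r$. If $\gamma<4^{-d}/2$, the index $i$ is the same for all $k$. For $j\neq i$, (\ref{sub}) then gives
$$M_j(r_{k+1})\leq\gamma^{1/2}\sup_{B_{r_{k+1}}}G_j\leq C\gamma^{1/2}M_j(r_k).$$
If $C\gamma^{1/2}<1/100$, this contradicts (\ref{lower}). The claim is proved.

At a small radius satisfying (\ref{scale}), (\ref{sub}) gives
\begin{equation}\label{all}
M_i(3r)\geq C^{-1}\eta\,M(4r)\quad\text{for every }i.
\end{equation}
Some $\Omega_i$ fills at most a fraction $1/m$ of $B_{3r}$, and for this index $M_i(3r)\leq Cm^{-1/2}M(4r)$. This bounds $m$.

Suppose finally that no $\varepsilon_0$ exists. Take a sequence of operators, domains, points and small radii satisfying (\ref{scale}), along which $\operatorname{osc}(a;x,4r)$ and the relative errors in (\ref{point}) tend to $0$. Rescale so that $x=0$, $r=1$ and $M(4)=1$. Along a subsequence, $a$ converges in $L^2(B_4)$ to a constant elliptic matrix $a_0$. By (\ref{sub}), we may also assume that $G_1,G_2,G_3$ converge to limits $w_1,w_2,w_3$, weakly in $H^1(B_3)$ and strongly in $L^2(B_3)$.

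By (\ref{all}) no $w_i$ is zero, and $w_iw_j=0$ for $i\neq j$. By (\ref{point}) and (\ref{sub}), $\operatorname{div}(a_0\nabla(w_1-w_2))=0$ in $B_3$. So $w_1-w_2$ is real analytic, and it vanishes on $\{w_3>0\}$, which has positive measure. Hence $w_1=w_2$, and so $w_1=0$, a contradiction.
\end{proof}

\begin{cor}
For $d\geq3$, let $m(d,\Lambda)$ be the supremum of the number of disjoint domains whose elliptic measures have a common part, over all operators (\ref{L}) with constant $\Lambda$. Then $m(d,\Lambda)$ is finite, equals $2$ for $\Lambda$ close to $1$, and tends to infinity with $\Lambda$.
\end{cor}

\begin{proof}
Two adjacent cubes show that $m(d,\Lambda)\geq2$. Theorem \ref{converse} gives finiteness. When $\Lambda$ is close to $1$, all oscillations of $a$ are smaller than $\varepsilon_0(d,2)$, so the same theorem gives $m(d,\Lambda)=2$. The last assertion follows from Theorem \ref{main}.
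\end{proof}

\begin{rem}
Our constants are not explicit. We determine neither the smallest $\Lambda$ for which triple points appear nor the rate of growth of $m(d,\Lambda)$.
\end{rem}

\end{document}
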